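# Knot homology in the solid torus and sheaves on flag Quot schemes of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** To an affine braid $\beta$ and an integer $r\ge1$ we attach a complex of sheaves on a non-commutative flag Quot scheme of rank $r$. After a twist by a Koszul complex, its direct image is a complex $\mathcal H(\beta)$ on a space of $r\times r$ matrices over $\mathbb C\langle x,y\rangle$. We prove that $\mathcal H(\beta)$ is an isotopy invariant of the closure of $\beta$ in the solid torus, and that stacking of links goes to tensor product. These complexes generate a monoidal triangulated category whose localized Grothendieck ring is the whole HOMFLY-PT skein algebra of the solid torus. The invariance theorem of Oblomkov and Rozansky corresponds to $r=1$ and the zero matrix.

## 1. Introduction

### 1.1. Motivation

Oblomkov and Rozansky [OR1] attach to a braid a complex of sheaves on a non-commutative nested Hilbert scheme. Their main theorem says that its cohomology, with coefficients in the exterior powers of a tautological bundle, is an invariant of the closure of the braid in $S^3$. They later identified this invariant with Khovanov–Rozansky homology [OR3]; see [GNR], [HL] for other forms of the relation with Hilbert schemes. In [OR2] they realized the affine braid group by matrix factorizations and showed that the cyclic vector trivializes the affine generator. Their invariant therefore forgets the flag pole.

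If the pole is kept, closures of affine braids are arbitrary oriented links in a solid torus. The HOMFLY-PT invariant of such a link is its class in the skein algebra, which is a polynomial ring in infinitely many variables [Tu], [HK], [La].

Several related homology theories are known. Annular $\mathfrak{gl}_N$ homology [QR] is defined for all links, but it specializes $a$ to $q^N$. The annular HOMFLY-PT invariants of [QRS], [GW] concern closed braids that run around the solid torus in one direction. The construction of [RT] treats the pole as a coloured strand. We know of no earlier categorification of the skein algebra itself.

Here we obtain one by changing the construction of [OR1] in two ways. The cyclic vector becomes $r$ vectors, and the exterior algebra becomes the Koszul complex of $r$ relations among these vectors.

### 1.2. Main result

Fix vector spaces $W,W'$ of the same dimension $r\ge 1$, and let $V=\mathbb C^n$. A triple $(X,Y,v)\in\mathrm{End}(V)^2\times \mathrm{Hom}(W,V)$ is *stable* if $\mathbb C\langle X,Y\rangle\, v(W)=V$. Let $B$ be a Borel subgroup of $\mathrm{GL}(V)$, with Lie algebra $\mathfrak b$ and nilradical $\mathfrak n$. The free flag Quot scheme is
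$$\mathrm{Quot}^{free}_n=\{\text{stable }(X,Y,v)\in\mathfrak b\times\mathfrak n\times\mathrm{Hom}(W,V)\}/B .$$
We also write $V$ for the tautological bundle on it.

Let $U\subset\mathbb C\langle x,y\rangle$ be the space of polynomials of degree at most $N$, where $N\geq 0$ is arbitrary. Put
$$\mathbb M=\mathbb M_r=\mathrm{Hom}(W',W\otimes U).$$
A matrix $\varphi\in\mathbb M$ gives a section $\varphi(X,Y)v$ of $\mathrm{Hom}(W',V)$. Let $\mathcal K=\Lambda^\bullet(W'\otimes V^\vee)$ be the Koszul complex of this section on $\mathrm{Quot}^{free}_n\times\mathbb M$.

All sheaves are equivariant for $\mathrm{GL}(W)\times \mathrm{GL}(W')\times\mathbb C^*\times\mathbb C^*$. The last two factors have characters $\mathbf q,\mathbf t$. The entries of $X$ and $Y$ have degrees $\mathbf q^2$ and $\mathbf q^{-2}\mathbf t^2$, and differentials have degree $\mathbf t$. We pass to the double cover of the group that has a character $\mathbf a$ with
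$$\mathbf a^2=\det W'\otimes(\det W)^{-1}.$$
We write $D(\mathbb M)$ for the resulting derived category of complexes (see §2.2).

The affine braid group $\mathfrak{Br}^{aff}_n$ is generated by $\sigma_1,\dots,\sigma_{n-1}$ and by $\tau$, which wraps the first strand around the pole. Let $\mathrm{wr}(\beta)$ be the sum of the exponents of the $\sigma_i$ in $\beta$. Let $L(\beta)$ be the closure of $\beta$ in the solid torus complementary to the closed pole.

For each $\beta\in\mathfrak{Br}^{aff}_n$ we construct a coherent complex $\mathbb S_\beta$ on $\mathrm{Quot}^{free}_n$. With $\mathrm{pr}$ the projection to $\mathbb M$, we set
$$\mathbb H(\beta)=\mathrm{pr}_*(\mathbb S_\beta\otimes\mathcal K),\qquad 
\mathcal H(\beta)=\mathbf q^{\,n}\,\mathbf t^{-\mathrm{wr}(\beta)}\,\mathbf a^{\mathrm{wr}(\beta)-n}\;\mathbb H(\beta)\in D(\mathbb M).$$

**Theorem 1.1.** *For all $r$ and $N$, the isomorphism class of $\mathcal H(\beta)$ in $D(\mathbb M)$ depends only on the isotopy class of the oriented link $L(\beta)$ in the solid torus.*

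We may therefore write $\mathcal H(L)$, and we put $\mathcal H(\emptyset)=\mathcal O_{\mathbb M}$. Every derived fibre of $\mathcal H(L)$ is a link homology.

For $r=1$ the Quot scheme is the scheme $\mathrm{Hilb}^{free}_{1,n}$ of [OR1]. At $\varphi=0$ the complex $\mathcal K$ is then the sum of the exterior powers of the dual tautological bundle. For braids not involving $\tau$, this case of Theorem 1.1 is the main theorem of [OR1], with our own normalization of gradings and twists.

The solid torus is an annulus times an interval, so links can be stacked. Write $L\cdot L'$ for the result.

**Theorem 1.2.** *For any oriented links $L,L'$ in the solid torus,*
$$\mathcal H(L\cdot L')\cong\mathcal H(L)\otimes^{\mathbb L}_{\mathcal O_{\mathbb M}}\mathcal H(L').$$

### 1.3. The skein algebra

Let $\mathcal R=\mathbb Z[\mathbf a^{\pm1},\mathbf q^{\pm1},(1-\mathbf q^2)^{-1}]$. The skein algebra $\mathrm{Sk}$ is the $\mathcal R$-span of oriented links in the solid torus, modulo
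$$\mathbf a^{-1}L_+-\mathbf a\,L_-=(\mathbf q^{-1}-\mathbf q)\,L_0,\qquad \text{unknot}=\frac{\mathbf a^{-1}-\mathbf a}{\mathbf q^{-1}-\mathbf q}\cdot\emptyset .$$
By [Tu], [HK], [La] it is the polynomial algebra on the knots $A_k=L(\tau^k)$, where $k\ne0$ and $\tau\in\mathfrak{Br}^{aff}_1$.

Let $\chi_r(L)$ be the equivariant Euler characteristic ($\mathbf t=-1$) of the derived fibre of $\mathcal H(L)$ at $0\in\mathbb M_r$. Let $w_i,w_i'$ be the weights of $W,W'$, and define $h_k,h_k^*$ by
$$\sum_k h_kz^k=\prod_i\frac{1-w_i'z}{1-w_iz},\qquad \sum_k h^*_kz^k=\prod_i\frac{1-z/w_i'}{1-z/w_i}.$$
Let $\mathcal T\subset\prod_{r\ge1}D(\mathbb M_r)$ be the full triangulated subcategory generated by the objects $\mathbf q^i\mathbf a^j\mathcal H(L)$. By Theorem 1.2 it is closed under tensor product.

**Theorem 1.3.**

1. *The map $\chi_r$ is an $\mathcal R$-algebra homomorphism on $\mathrm{Sk}$, and for $k>0$*
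$$\chi_r(A_k)=\frac{\mathbf a^{-1}h_k}{\mathbf q^{-1}-\mathbf q},\qquad \chi_r(A_{-k})=\frac{-\mathbf a\,h^*_k}{\mathbf q^{-1}-\mathbf q}.$$
*It is injective on the subalgebra generated by the $A_k$ with $|k|<r$.*
2. *The assignment $L\mapsto[\mathcal H(L)]$ is a ring isomorphism $\mathrm{Sk}\cong K_0(\mathcal T)[(1-\mathbf q^2)^{-1}]$.*

Our results concern isomorphism classes. We do not construct maps for link cobordisms.

### 1.4. Braids and matrix factorizations

The space, the potential and the crossing factorizations that we use are, up to twists, those of [OR1], [OR2]. The idea of proving Markov invariance on a projective bundle also comes from [OR1]. Our proofs do not depend on these papers: we take the braid relations from Bezrukavnikov and Riche [BR], as was done in [AK].

Theorem 1.2 does not follow from the Markov moves. It rests on an exchange relation (Theorem 6.1), which slides a closed strand past an open one. For ordinary braids and Soergel bimodules, the corresponding move was proved by Ballinger and Conners [BC]. Our proof is geometric and allows braids that wind around the pole. The birational map in it is modelled on Neguț's moduli space of quadruples of sheaves [Ne] and its use by Zhao [Zh].

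### 1.5. Structure of the paper

Section 2 fixes notation and collects the basic lemmas. Section 3 constructs $\mathbb S_\beta$. Section 4 introduces the functors that add and close a strand. Theorem 1.1 is proved in Section 5, Theorem 1.2 in Section 6 and Theorem 1.3 in Section 7.

## 2. Basic spaces and matrix factorizations

### 2.1. Notations, conventions

We work over $\mathbb C$, and all functors are derived. Put $G_n=\mathrm{GL}(V)$, $Q=\mathbf q^2$ and $T=\mathbf q^{-2}\mathbf t^2$. Then $X:QV\to V$ and $Y:TV\to V$ preserve degrees.

A flag is a chain $F=(V=F_0\supset F_1\supset\dots\supset F_n=0)$, and $L_i=F_{i-1}/F_i$. Thus $L_n$ is a line in $V$. The flag determines $\mathfrak b_F\supset\mathfrak n_F$, and $X\in\mathfrak b_F$ acts on $L_i$ by a scalar $x_i$. Primes refer to a second flag $F'$. The unframed space and its potential are
$$\mathcal X^\circ_n=\{(F,X;F',Y):X\in\mathfrak b_F,\ Y\in\mathfrak n_{F'}\}=\tilde{\mathfrak g}\times\tilde{\mathcal N},\qquad w=\mathrm{Tr}(XY).$$
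The potential vanishes on $\Delta=\{F=F'\}$, and $\Delta/G_n=(\mathfrak b\times\mathfrak n)/B$.

By base change, $\mathcal H(\beta)$ for a given $N$ is the restriction of $\mathcal H(\beta)$ for any larger $N$. So in proving Theorems 1.1 and 1.2 we may, and do, assume that $N$ exceeds the number of strands of every braid involved. Then $W\otimes U\to V$ is onto for each stable triple. Hence
$$\mathfrak Q_n=\{(X,Y,v,\varphi):\ (X,Y,v)\text{ stable},\ \varphi(X,Y)v=0\}/G_n$$
is a vector bundle over the smooth variety of stable triples. It is smooth over the stack $\mathrm{End}(V)^2/G_n$.

Let $\mathcal X_n$ be the variety of points of $\mathfrak Q_n$ with flags $F,F'$ such that $X\in\mathfrak b_F$ and $Y\in\mathfrak n_{F'}$. It is smooth over $\mathcal X_n^\circ/G_n$, and $\mathcal X_0=\mathbb M$. Subvarieties, correspondences and sheaves on $\mathcal X^\circ_n$ keep their names when pulled back to $\mathcal X_n$. The complex $\mathcal K$ resolves the structure sheaf of $\Delta\subset \mathcal X_n$, viewed as a subvariety of $\mathrm{Quot}_n^{free}\times\mathbb M$.

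### 2.2. Matrix factorizations: three lemmas

Let $w$ be a function of degree $\mathbf t^2$ on a variety $Z$ whose functions have even $\mathbf t$-degree. A *factorization* is an equivariant quasi-coherent sheaf with an endomorphism $d$ of degree $\mathbf t$ such that $d^2=w$. A sheaf killed by $w$ is a factorization with $d=0$.

Factorizations form an abelian category $\mathcal A(Z,w)$. Let $\mathrm{MF}(Z,w)$ be their homotopy category modulo totalizations of short exact sequences, and put $D(Z)=\mathrm{MF}(Z,0)$. Totalization is an exact functor $D^b\mathcal A(Z,w)\to\mathrm{MF}(Z,w)$ that takes $[-1]$ to $\mathbf t$.

For pull-back, push-forward and tensor product on smooth varieties we refer to [BFK]. They are computed by finite resolutions in $\mathcal A$ whose underlying sheaves are flat or acyclic. So they lift to $D^b\mathcal A$, where they commute with forgetting $d$. Forgetting $d$ is exact and detects isomorphisms. Consequently the projection formula holds, and so does base change in Tor-independent squares. Singular schemes occur below only as correspondences between smooth varieties, and the same remarks apply to them.

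**Lemma 2.1.** *Suppose the underlying complex of an object of $D^b\mathcal A(Z,w)$ is isomorphic to a single sheaf in cohomological degree zero, with only even $\mathbf t$-degrees. Then the object is that sheaf with $d=0$.*

*Proof.* The object has only one cohomology object, and an endomorphism of odd degree vanishes on it. ∎

**Lemma 2.2.** *Let $w=ef$, where $e$ and $f$ are regular sections of line bundles $\mathcal N$ and $\mathbf t^{-2}\mathcal N^{-1}$. Then $\mathcal O_{e=0}\cong\mathbf t^{-1}\mathcal N^{-1}\otimes\mathcal O_{f=0}$ in $\mathrm{MF}(Z,w)$.*

*Proof.* The factorization $\mathcal O\oplus\mathbf t^{-1}\mathcal N^{-1}$ with differentials $e,f$ surjects onto both objects. Both kernels are contractible. ∎

**Lemma 2.3.** *Let $i:M\to Z$ be the zero locus of a regular section $s$ of a vector bundle on a smooth variety. Let $p:\mathcal W\to Z$ be a closed embedding followed by a smooth morphism. Let $H_j$ be the Koszul homology sheaves of $p^*s$, regarded as sheaves on $p^{-1}(M)$. If $\mathcal G$ is a factorization of $p^*w$ with flat underlying sheaf, then $i^*p_*\mathcal G$ is an iterated extension of the objects $\mathbf t^{-j}p_*(\mathcal G\otimes H_j)$.*

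*Proof.* By smooth base change we may assume that $p$ is a closed embedding. In $D^b\mathcal A(M,w)$ the cohomology objects of $i^*p_*\mathcal G$ are $\mathrm{Tor}_j(\mathcal G,\mathcal O_M)=\mathcal G\otimes H_j$, with the differential induced by $d$. Now totalize the truncation filtration. ∎

### 2.3. Geometry of extensions

**Proposition 2.4.** *Let $(X,Y,v)$ be a stable triple on a space $V$ of dimension $m$, and let $x,y$ be scalars. The stable extensions of this triple by a line $L$, on which $X,Y$ act by $x,y$, form the space $\mathbb P(\mathcal E)$ of rank one quotients $\mathcal E\to L$, where*
$$\mathcal E=\ker\big((X-x,\ Y-y,\ v):QV\oplus TV\oplus W\to V\big).$$
*Here $\operatorname{rk}\mathcal E=m+r$ and $\det\mathcal E=\mathbf t^{2m}\det V\det W$. The same holds in families.*

*Proof.* The displayed map is onto. Otherwise some functional would kill its image, and the kernel of that functional would be a proper invariant subspace containing $v(W)$.

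Once a linear splitting is chosen, an extension is a map $\xi:QV\oplus TV\oplus W\to L$. Changing the splitting adds to $\xi$ a map that factors through $V$. So the extension is determined by $\xi|_{\mathcal E}$. It is unstable exactly when $L$ has an invariant complement containing the image of $W$, that is, when $\xi|_{\mathcal E}=0$. ∎

In particular $\mathrm{Quot}_n^{free}$ is a tower of projective bundles over the space $\mathbb C^n$ with coordinates $x_1,\dots,x_n$.

## 3. Generators of the braid group

### 3.1. Two kinds of correspondences

Consider pairs of flags $F,F'$ that differ at most in $F_i$. The plane $\Pi=F_{i-1}/F_{i+1}$ contains the lines $L_{i+1},L'_{i+1}$, and $L_iL_{i+1}=L_i'L'_{i+1}$. The natural map $\delta:L'_{i+1}\to L_i$ vanishes where $F=F'$. Put
$$Z_i=\{(F,F',X):X\in\mathfrak b_F,\ (X-x_{i+1})\Pi\subset L'_{i+1}\},\qquad Z_i'=\{(F,F',Y):Y\in\mathfrak n_F\cap\mathfrak n_{F'}\}.$$
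On $Z_i$ the operator $X$ also preserves $F'$, with the eigenvalues $x_i,x_{i+1}$ interchanged. The variety $Z_i$ is smooth and symmetric in $F,F'$. It is the variety $Z_s$ of [BR].

Define kernels on $\tilde{\mathfrak g}\times\tilde{\mathfrak g}$ and on $\tilde{\mathcal N}\times\tilde{\mathcal N}$ by
$$k_{\sigma_i^{-1}}=\mathbf q^{-1}\mathcal O_{Z_i},\qquad k_{\sigma_i}=k_{\sigma_i^{-1}}\otimes L_i^{-1}L'_{i+1},$$
$$k'_{\sigma_i^{-1}}=\mathbf q\mathbf t^{-1}L_i^{-1}L_i'\otimes\mathcal O_{Z_i'},\qquad k'_{\sigma_i}=k'_{\sigma_i^{-1}}\otimes L_i^{-1}L'_{i+1}.$$
Let $k_{\tau^{\pm1}}$ and $k'_{\tau^{\pm1}}$ be the line bundle $L_1^{\pm1}$ on the diagonal.

These correspondences do not change $X$ or $Y$, so they preserve $w$. For each generator $g$ we get functors on factorizations on $\mathcal X_n^\circ$ and on $\mathcal X_n$:
$$\Phi_g\mathcal F=p_{1*}(k_g\otimes p_2^*\mathcal F),\qquad \Psi_g\mathcal F=p_{2*}(k'_g\otimes p_1^*\mathcal F).$$
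The functor $\Phi_g$ modifies the flag attached to $X$, and $\Psi_g$ modifies the flag attached to $Y$. By base change, every $\Phi_g$ commutes with every $\Psi_h$, and both commute with pull-back from $\mathcal X_n^\circ$ to $\mathcal X_n$.

**Proposition 3.1.** *On $\mathcal X_n^\circ$ the functors $\Phi_g$ satisfy the relations of $\mathfrak{Br}_n^{aff}$ up to isomorphism.*

*Proof.* We use [BR, Theorem 1.3.2 and §1.5, in particular Lemma 1.5.1]. In our notation it says that the equivariant kernels $k_{\sigma_i}$ and $k_{\sigma_i^{-1}}$ are mutually inverse under convolution and satisfy the braid relations. It is stated for $\mathrm{SL}_n$. The case of $\mathrm{GL}_n$ follows, because the scalar matrices split off and the centre acts trivially on these kernels.

The definition of $k_{\sigma_1}$ reads $k_{\sigma_1}=L_1^{-1}\star k_{\sigma_1^{-1}}\star L_2$. Hence $k_{\sigma_1}\star L_1\star k_{\sigma_1}=L_2$, which commutes with $L_1$. Also $L_1=L_1'$ on $Z_i$ for $i\ge2$. These are the relations involving $\tau$. So the convolution of the kernels along any word representing $1$ is the structure sheaf of the diagonal.

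Now regard $k_g\boxtimes\mathcal O_{\tilde{\mathcal N}}$ as a factorization of $\mathrm{Tr}((X_1-X_2)Y)$ with $d=0$. Form the same convolution in $D^b\mathcal A$. By Lemma 2.1 it is the identity kernel. ∎

### 3.2. The braid complex

Put $\omega(F)=\mathbf t^{n(n-1)/2}\det(\mathrm{End}(V)/\mathfrak b_F)$. Define
$$\mathcal C_1=\omega\otimes\mathcal O_\Delta,\qquad \mathcal C_\beta=\Phi_\beta\,\mathcal C_1,$$
where $\Phi_\beta$ is the composite along a word for $\beta$. The factorization $\mathcal C_\beta$ is coherent, since the correspondences are proper over each factor. We define $\mathbb S_\beta$ as the pull-back of $\Delta^*\mathcal C_\beta$ from $(\mathfrak b\times\mathfrak n)/B$ to $\mathrm{Quot}_n^{free}$. If $\pi$ denotes the projection to $\mathbb M$, then on $\mathcal X_n$
$$\mathbb H(\beta)=\pi_*\Delta^*\mathcal C_\beta. \tag{3.1}$$

**Lemma 3.2.** *For every generator $g$ we have $\Psi_g\mathcal C_\beta\cong\mathcal C_{\beta g}$.*

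*Proof.* Since $\Psi_g$ commutes with $\Phi_\beta$, it suffices to show that $\Psi_g\mathcal C_1\cong\Phi_g\mathcal C_1$. This is clear for $\tau^{\pm1}$.

Consider the smooth locus in $\mathcal X_n^\circ$ where $F,F'$ differ at most in $F_i$. There $X-x_{i+1}$ induces a map $e:QL_i\to L_i'$, and $Y$ induces a map $\bar Y:TL_i'\to L'_{i+1}$. Put $f=\delta\bar Y$. Then
$$w=\mathrm{Tr}_\Pi\big((X-x_{i+1})Y\big)=ef .$$
The divisor $e=0$ is defined by the condition $Z_i$, and the divisor $f=0$ by the condition $Z_i'$. Lemma 2.2, for either of the potentials $\pm w$, gives
$$\mathbf q^{-1}\mathcal O_{e=0}\cong\mathbf q\mathbf t^{-1}L_iL_i'^{-1}\otimes\mathcal O_{f=0}. \tag{3.2}$$

Multiply (3.2) by $\omega(F')=\omega(F)\,(L_i^{-1}L_i')^2$. The left side becomes $\Phi_{\sigma_i^{-1}}\mathcal C_1$, and the right side becomes $\Psi_{\sigma_i^{-1}}\mathcal C_1$. For $\sigma_i$, multiply further by $L_i^{-1}L_{i+1}'$. ∎

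## 4. Induction functors

Let $i:M_n\to\mathcal X_n$ be the locus where the lines $L_n$ and $L_n'$ coincide. It is the zero locus of a regular section of $\mathrm{Hom}(L_n,V/L_n')$, and its normal bundle is $\mathcal N_n=\mathrm{Hom}(L_n,V/L_n)$. Passing to $V/L_n$ gives a map $q:M_n\to\mathcal X_{n-1}$. This map respects the potentials, because $Y$ kills $L_n$.

Write $\mathrm{MF}_n=\mathrm{MF}(\mathcal X_n,w)$. Define $\iota:\mathrm{MF}_{n-1}\to\mathrm{MF}_n$ and $\varepsilon:\mathrm{MF}_n\to\mathrm{MF}_{n-1}$ by
$$\iota\mathcal F=i_*\big(\mathbf t^{n-1}\det\mathcal N_n\otimes q^*\mathcal F\big),\qquad \varepsilon\mathcal F=q_*i^*\mathcal F .$$
We regard $\mathfrak{Br}_{n-1}^{aff}$ as a subgroup of $\mathfrak{Br}^{aff}_n$ in the standard way.

**Proposition 4.1.** *The functors $\iota$ and $\varepsilon$ commute with $\Phi_g$ and $\Psi_g$ for all generators $g$ of $\mathfrak{Br}_{n-1}^{aff}$. Moreover $\iota\mathcal C_\beta\cong\mathcal C_\beta$ for $\beta\in\mathfrak{Br}^{aff}_{n-1}$, and $\varepsilon^n\mathcal C_\beta\cong\mathbb H(\beta)$ for $\beta\in\mathfrak{Br}_n^{aff}$.*

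*Proof.* The correspondence of such a $g$ does not move $L_n$ or $L_n'$. Its restriction to $M_n$ is therefore the same through either projection, and it equals the pull-back along $q$ of the correspondence on $\mathcal X_{n-1}$.

The squares involving $i$ are Tor-independent, because the correspondence is flat over the space of pairs $(L_n,L_n')$. The squares involving $q$ are Tor-independent, because $M_n$ and $\mathcal X_{n-1}$ are both smooth over $\mathcal X^\circ_{n-1}/G_{n-1}$. The first claim follows by base change.

In the same way $\Delta\subset M_n$ is the Tor-independent preimage of $\Delta\subset\mathcal X_{n-1}$. The line bundles $\omega$ in ranks $n$ and $n-1$ differ by $\mathbf t^{n-1}\det\mathcal N_n$. This gives $\iota\mathcal C_1\cong\mathcal C_1$ and, by induction, $\varepsilon^n\cong\pi_*\Delta^*$. Now use (3.1). ∎

For $n\ge2$ let $D_n\subset M_n$ be the smooth divisor $x_n=x_{n-1}$. Let $\rho:D_n\to\mathcal X_{n-1}$ be the restriction of $q$. The next lemma is where the equality $\dim W=\dim W'$ enters.

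**Lemma 4.2.** *We have $\rho_*\mathcal O=\mathcal O$ and $\rho_*L_n^{-k}=0$ for $1\le k\le n-2$. Moreover*
$$\rho_*L_n^{-(n-1)}=\mathbf t^{-n}\mathbf a^2\det(V/L_n)^{-1}.$$

*Proof.* By Proposition 2.4, $D_n$ lies in a bundle $\mathbb P(\mathcal E)\to\mathcal X_{n-1}$ with fibre $\mathbb P^{n-2+r}$ and with $L_n=\mathcal O(1)$. It is cut out by the regular section $\varphi(X,Y)v$ of $\mathrm{Hom}(W',L_n)$. So $L_n^{-k}$ has a Koszul resolution with terms $\Lambda^jW'\otimes\mathcal O(-k-j)$, $0\le j\le r$.

For $0\le k\le n-1$ all these terms are acyclic on the fibres, except those with $(k,j)=(0,0)$ and $(k,j)=(n-1,r)$. The first contributes $\mathcal O$. The second contributes $\mathbf t^{n-2}\det W'\otimes\det\mathcal E^{-1}$, and $\det\mathcal E=\mathbf t^{2(n-1)}\det(V/L_n)\det W$. ∎

## 5. Link invariant

We use the Markov theorem for the solid torus [GL], [La]. Every oriented link is the closure of an affine braid. Two closures are isotopic if and only if the braids are related by conjugations and by the moves $\beta\leftrightarrow\sigma_{n-1}^{\pm1}\beta$, where $\beta\in\mathfrak{Br}^{aff}_{n-1}\subset \mathfrak{Br}^{aff}_{n}$ and $n\ge2$.

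### 5.1. Conjugation

**Proposition 5.1.** *For every generator $g$ we have $\mathbb H(g\beta)\cong\mathbb H(\beta g)$.*

*Proof.* By Lemma 3.2 it suffices to compare $\pi_*\Delta^*\Phi_g\mathcal F$ with $\pi_*\Delta^*\Psi_g\mathcal F$. For $\tau^{\pm1}$ they are equal.

Let $g=\sigma_i^{\pm1}$. Both correspondences are flat over the space of pairs of output flags, so base change applies. With the projection formula it identifies the two objects with
$$\pi_*\big(\mathcal F\otimes k_g(F',F)\big)\quad\text{and}\quad\pi_*\big(\mathcal F\otimes k'_g(F',F)\big).$$
Here the kernels have their two flags interchanged. They are factorizations of $-w$ on $\mathcal X_n$, supported on $e=0$ and on $f=0$ respectively.

For $g=\sigma_i^{-1}$ they are the two sides of (3.2). For $g=\sigma_i$ both are multiplied by the same line bundle. ∎

### 5.2. Markov moves

**Proposition 5.2.** *For $n\ge2$ and $\mathcal F\in\mathrm{MF}_{n-1}$,*
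$$\varepsilon\,\Phi_{\sigma_{n-1}}\iota\mathcal F\cong\mathbf q^{-1}\mathbf t\,\mathcal F,\qquad \varepsilon\,\Phi_{\sigma_{n-1}^{-1}}\iota\mathcal F\cong\mathbf q^{-1}\mathbf t^{-1}\mathbf a^2\mathcal F .$$

*Proof.* Let $\mathcal W$ be the smooth variety of points of $\mathfrak Q_n$ with flags $F,\tilde F,F'$ such that
$$(F,\tilde F,X)\in Z_{n-1},\qquad Y\in\mathfrak n_{F'},\qquad \tilde L_n=L_n'.$$
Forgetting $\tilde F$ is a closed embedding $\mathcal W\to\mathcal X_n$. By base change, $\Phi_{\sigma_{n-1}^{\pm1}}\iota\mathcal F$ is the direct image of the pull-back of $\mathcal F$ to $\mathcal W$, twisted by $\mathbf t^{n-1}\det\mathcal N_n\otimes k_{\sigma_{n-1}^{\pm1}}$.

On $\mathcal W$ the section defining $M_n$ takes values in the line subbundle $\mathrm{Hom}(L_n,F_{n-2}/L_n')$. As a section of this line bundle, it cuts out the divisor $F=\tilde F$, which is $D_n$. So its Koszul homology sheaves are the bundles $\Lambda^j\mathcal G^\vee$ on $D_n$, where
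$$\mathcal G=\mathrm{Hom}(L_n,V/F_{n-2}),\qquad \operatorname{rk}\mathcal G=n-2 .$$
On $D_n$ we have $\det\mathcal N_n=L_{n-1}L_n^{-1}\det\mathcal G$ and $k_{\sigma_{n-1}}=\mathbf q^{-1}L_{n-1}^{-1}L_n$.

Put $m=n-2-j$ and apply Lemma 2.3. For the positive crossing, the object in question is an iterated extension of
$$\mathbf q^{-1}\mathbf t^{m+1}\,\mathcal F\otimes\Lambda^m(V/F_{n-2})\otimes\rho_*L_n^{-m},\qquad 0\le m\le n-2 .$$
For the negative crossing the pieces are
$$\mathbf q^{-1}\mathbf t^{m+1}\,\mathcal F\otimes L_{n-1}\otimes\Lambda^m(V/F_{n-2})\otimes\rho_*L_n^{-m-1},\qquad 0\le m\le n-2 .$$
By Lemma 4.2 only $m=0$ survives in the first case, and only $m=n-2$ in the second. Since $L_{n-1}\det(V/F_{n-2})=\det(V/L_n)$, the surviving pieces are the stated ones. ∎

### 5.3. Proof of Theorem 1.1

Conjugation invariance is Proposition 5.1. Take $\mathcal F=\mathcal C_\beta$ in Proposition 5.2 and apply $\varepsilon^{n-1}$. This shows that the two Markov moves multiply $\mathbb H$ by $\mathbf q^{-1}\mathbf t$ and by $\mathbf q^{-1}\mathbf t^{-1}\mathbf a^2$. They multiply the normalizing factor $\mathbf q^n\mathbf t^{-\mathrm{wr}}\mathbf a^{\mathrm{wr}-n}$ by $\mathbf q\mathbf t^{-1}$ and by $\mathbf q\mathbf t\mathbf a^{-2}$. So $\mathcal H$ is unchanged. ∎

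## 6. Two crossings and a closed strand

The goal of this section is the following exchange relation.

**Theorem 6.1.** *For $n\ge1$ and $\mathcal F\in\mathrm{MF}_n$,*
$$\varepsilon\,\Phi_{\sigma_n}\Psi_{\sigma_n^{-1}}\,\iota\mathcal F\cong\iota\,\varepsilon\mathcal F .$$

The left side is computed on a scheme that is the union of two closed parts. One part contributes nothing, by Lemma 4.2. The other gives the right side.

### 6.1. The correspondence

In §§6.1–6.3 we have $\dim V=n+1$. Let $\mathcal W$ be the scheme of points of $\mathfrak Q_{n+1}$ with four flags such that
$$(F^1,F^2,X)\in Z_n,\qquad (F^3,F^4,Y)\in Z_n',$$
and such that $F^2$ and $F^3$ have the same line $\mu$. Let $\lambda_1,\lambda_4$ be the lines of $F^1,F^4$. Let $\Pi_X$ be the common plane of $F^1,F^2$, and $\Pi_Y$ that of $F^3,F^4$.

There are two maps. The map $\nu:\mathcal W\to\mathcal X_n$ passes to $V/\mu$ with the flags $F^2,F^3$. The map $p:\mathcal W\to\mathcal X_{n+1}$ keeps the flags $F^1,F^4$. By base change,
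$$\Phi_{\sigma_n}\Psi_{\sigma_n^{-1}}\iota\mathcal F\cong p_*(\Theta\otimes\nu^*\mathcal F).$$
Here $\Theta$ is the product of the twists in $\iota$, $k_{\sigma_n}$ and $k'_{\sigma_n^{-1}}$, namely
$$\Theta=\mathbf t^{n-1}\mu^{1-n}\det(V/\Pi_Y)\otimes(\Pi_Y/\lambda_4)\otimes(\Pi_X/\lambda_1)^{-1}. \tag{6.1}$$

We apply Lemma 2.3 to the section $s:\lambda_1\to V/\lambda_4$. Its zero set is the union of
$$\mathcal B=\{\lambda_1=\lambda_4,\ \Pi_X=\Pi_Y\}\quad\text{and}\quad\{\lambda_1=\lambda_4=\mu\}.$$
The second locus is $D_{n+1}$. On it both $\nu$ and $qp$ restrict to $\rho$.

The scheme $\mathcal W$ is singular, so we embed it in a smooth variety $\mathcal W^+$. To define $\mathcal W^+$, replace the condition $Z_n'$ by the following conditions:

- $Y$ preserves $F^3$ and $F^4$, and is nilpotent on $V/\Pi_Y$;
- $Y$ kills $\lambda_4$ and maps $\Pi_Y$ into $\mu$.

Let $y$ be the eigenvalue of $Y$ on $\mu$. Then $\mathcal W$ is the divisor $y=0$ in $\mathcal W^+$. Indeed, on $\Pi_Y$ both sets of equations say that $Y$ kills both lines and has image in each of them. Let $\mathcal B^+\subset\mathcal W^+$ be the smooth subvariety defined by the same flag conditions as $\mathcal B$.

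**Lemma 6.2.** *The Koszul homology sheaves of $s$ on $\mathcal W$ have finite filtrations with the following quotients. The sheaf $\mathcal O_{\mathcal B}$ occurs once, in degree zero. Every other quotient is a sheaf on $D_{n+1}$ of the form $\mu^j\otimes\rho^*\mathcal S$, with $0\le j\le n-2$ and $\mathcal S$ coherent on $\mathcal X_n$.*

*Proof.* First work on the smooth variety $\mathcal W_0$ of the four flags alone. The composite of $s$ with $V/\lambda_4\to V/\Pi_Y$ is the product of
$$\delta:\lambda_1\to\Pi_X/\mu\quad\text{and}\quad u:\Pi_X/\mu\to V/\Pi_Y .$$
Near a zero of $s$ we can therefore write $s=(s',\delta u_1,\dots,\delta u_{n-1})$. Those of the functions $s',\delta,u_k$ that vanish at the point are part of a coordinate system. To see this, move $\lambda_4$, $\lambda_1$ and $\Pi_X$ respectively.

So locally we need the Koszul homology of $\delta u$ on $\{s'=0\}$. Let $\mathcal Z_j$ be the cycles in the Koszul complex of $u$, which is exact in positive degrees. Then $H_j=\mathcal Z_j/\delta\mathcal Z_j$ for $j\ge1$, and this vanishes for $j\ge n-1$. The sheaf $H_0$ maps onto $\mathcal O/(u)$, with kernel $I=(u)/\delta(u)$. For $n=1$ we have $I=0$.

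Let $C=\{\lambda_1=\lambda_4=\mu\}$, which is locally $\{s'=\delta=0\}$. The sheaves $I$ and $H_j$ for $j\geq 1$ are killed by its ideal. Restricting the Koszul complex to $C$ gives canonical maps
$$I\to\mathcal O_C,\qquad H_j\to\Lambda^j\big(\mu\otimes(V/\mu)^\vee\big)\big|_C .$$
The first is injective because $\delta$ is not a zero divisor modulo $(u)$. The others are injective because the quotient of a Koszul term by its cycles has no $\delta$-torsion.

Now $C$ is a homogeneous bundle over $\mathbb P(V)$, whose fibre is the variety of pairs of flags in $V/\mu$. The subgroup that stabilizes $\mu$ and acts trivially on $V/\mu$ acts trivially on this fibre. It acts on the $j$-th target above by the character $\mu^j$. Hence $I$ (with $j=0$) and each $H_j$ has the form $\mu^j\otimes\mathcal S_0$, where $\mathcal S_0$ comes from the variety of pairs of flags in $V/\mu$.

The variety $\mathcal W^+$ is smooth over $\mathcal W_0/G_{n+1}$, so this description pulls back to $\mathcal W^+$. Both $D_{n+1}$ and $\mathcal X_n$ are flat over the stack of pairs of flags in $V/\mu$. So the pull-back of $\mathcal S_0$ has the form $\rho^*\mathcal S$, with $\rho^*$ derived.

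Finally, to pass from $\mathcal W^+$ to $\mathcal W$ we take the cone of multiplication by $y$. This function vanishes on $D_{n+1}$ and is not a zero divisor on $\mathcal B^+$. The long exact sequence gives the lemma. ∎

### 6.2. The main part

On $\mathcal B^+$ write $\lambda=\lambda_1=\lambda_4$ and $\Pi=\Pi_X=\Pi_Y$. Put
$$V_0=V/\Pi,\qquad L=\Pi/\mu,\qquad L'=\Pi/\lambda .$$
The map $\mu\to L'$ vanishes on the divisor $E=\{\lambda=\mu\}$, so $\mathcal O(E)=\mu^{-1}L'$. The two quotients $V/\mu$ and $V/\lambda$ are extensions of $V_0$ by $L$ and by $L'$. They define a map
$$\kappa:\mathcal B\to M_n\times_{\mathcal X_{n-1}}M_n .$$

**Lemma 6.3.** *This fibre product is Tor-independent, and the natural map $\mathcal O\to\kappa_*\mathcal O((n-1)E)$ is an isomorphism.*

*Proof.* We first drop some equations. Over $\mathcal X_{n-1}$, let $P$ parametrize the stable extensions of $V_0$ by a line with eigenvalues $(x,0)$, where $x$ varies. Let $P^+$ parametrize those with arbitrary eigenvalues $(x',y)$. By Proposition 2.4,
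$$\Xi=P\times_{\mathcal X_{n-1}}P^+$$
is smooth. Define $\hat{\mathcal B}$ like $\mathcal B^+$, but impose $\varphi(X,Y)v=0$ only on the quotient $V_0$. This variety is smooth, and $\kappa$ extends to a map $\hat\kappa:\hat{\mathcal B}\to\Xi$.

The map $\hat\kappa$ is projective. Indeed, $\hat{\mathcal B}$ is closed in the $\mathbb P^1$-bundle of lines $\lambda\subset\Pi$ over a two-step tower of extensions of $V_0$. That tower is projective over $\mathcal X_{n-1}\times\{(x,x',y)\}$.

Away from $E$ we have $V=(V/\mu)\times_{V_0}(V/\lambda)$. This triple is stable exactly when the two stable extensions are not isomorphic. So $\hat\kappa$ maps $\hat{\mathcal B}\setminus E$ isomorphically onto the complement of the diagonal $P\subset\Xi$.

The divisor $E$ parametrizes the stable extensions of $V/\mu$ by a line with eigenvalues $(x,0)$. By Proposition 2.4 it is a $\mathbb P^{n+r-1}$-bundle over the diagonal, and $\mathcal O(E)$ restricts to $\mathcal O(-1)$ on the fibres. As $\hat\kappa$ is a projective birational map of smooth varieties, we get
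$$\hat\kappa_*\mathcal O=\mathcal O,\qquad \hat\kappa_*\big(\mathcal O(kE)|_E\big)=0\quad(1\le k\le n+r-1). \tag{6.2}$$

Now restore the equations. The scheme $\mathcal B$ is cut out in $\hat{\mathcal B}$ by a regular sequence, consisting of $y$ and a section of $\mathrm{Hom}(W',\Pi)$. Let $K_{\mathcal B}$ be its Koszul complex. The derived fibre product of the two copies of $M_n$ is represented on $\Xi$ by the Koszul complex $K_\Xi$ of $y$ and a section of $\mathrm{Hom}(W',L\oplus L')$. The map $\Pi\to L\oplus L'$ takes one section to the other. It gives inclusions
$$\hat\kappa^*K_\Xi\subset\hat\kappa^*K_\Xi((n-1)E)\subset K_{\mathcal B}((n-1)E).$$
We show that $\hat\kappa_*$ kills each term of both quotients. For the first quotient this follows from (6.2) with $1\le k\le n-1$.

For the second, note that $L=L'$ on $E$. Let $\ell\subset(L\oplus L')^\vee|_E$ be the annihilator of the diagonal line; it is pulled back from $P$. The bundle $\Pi^\vee$ consists of the sections of $(L\oplus L')^\vee$ with at most a simple pole along $E$ and with residue in $\ell$.

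Filter $\Lambda^\bullet(W'\otimes\Pi^\vee)$ by the order $m$ of the pole. The $m$-th quotient is $\mathcal O(mE)|_E$ tensored with the span of the wedges that have at least $m$ factors in $W'\otimes\ell$. This span is a bundle pulled back from $P$, and it is zero for $m>r$. So (6.2) applies with $k=n-1+m$, $1\le m\le r$.

Hence $K_\Xi\to\hat\kappa_*\big(\mathcal O_{\mathcal B}((n-1)E)\big)$ is a quasi-isomorphism. Its source lies in cohomological degrees $\le0$ and its target in degrees $\ge0$. So both are sheaves, which proves both claims. ∎

### 6.3. Proof of Theorem 6.1

Replace $\mathcal F$ by a factorization with flat underlying sheaf, and apply Lemmas 2.3 and 6.2.

On $D_{n+1}$ the twist (6.1) is $\mu^{1-n}$ times a line bundle from $\mathcal X_n$. So each piece supported there contributes an object tensored with $\rho_*\mu^{-k}$, where $k=n-1-j$ lies between $1$ and $n-1$. This is zero by Lemma 4.2 in rank $n+1$.

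Only $\mathcal O_{\mathcal B}$ remains. On $\mathcal B$ we have $\nu=i\circ\mathrm{pr}_1\circ\kappa$ and $qp=i\circ\mathrm{pr}_2\circ\kappa$. Since $\mu=L'(-E)$,
$$\Theta|_{\mathcal B}=\mathbf t^{n-1}L'^{\,1-n}\det V_0\otimes\mathcal O((n-1)E)=\kappa^*\mathrm{pr}_2^*\big(\mathbf t^{n-1}\det\mathcal N_n\big)\otimes\mathcal O((n-1)E).$$
By Lemma 6.3, the projection formula and base change, the left side of Theorem 6.1 is
$$i_*\big(\mathbf t^{n-1}\det\mathcal N_n\otimes\mathrm{pr}_{2*}\mathrm{pr}_1^*\,i^*\mathcal F\big)\cong i_*\big(\mathbf t^{n-1}\det\mathcal N_n\otimes q^*q_*i^*\mathcal F\big)=\iota\varepsilon\mathcal F.\qquad∎$$

### 6.4. Proof of Theorem 1.2

For $\beta'\in\mathfrak{Br}^{aff}_n$ put
$$\mathrm{sh}(\beta')=(\sigma_1\cdots\sigma_n)\,\beta'\,(\sigma_1\cdots\sigma_n)^{-1}\in\mathfrak{Br}^{aff}_{n+1}.$$
This homomorphism sends $\sigma_i$ to $\sigma_{i+1}$ and $\tau$ to $\sigma_1\tau\sigma_1^{-1}$. So in $\mathrm{sh}^m(\beta')$ the last $n$ strands form $\beta'$, and they go to the pole and back on one side of the first $m$ strands.

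Let $\beta\in\mathfrak{Br}_m^{aff}$. In the closure of $\beta\,\mathrm{sh}^m(\beta')$, the last $n$ strands form a copy of $L(\beta')$ inside a ball. This ball meets the pole in an unknotted arc and misses $L(\beta)$. So the closure is $L(\beta)\cdot L(\beta')$.

Define functors
$$\mathrm{Sh}=\Phi_{\sigma_1}\cdots\Phi_{\sigma_n}\,\Psi_{\sigma_1^{-1}}\cdots\Psi_{\sigma_n^{-1}}\,\iota:\ \mathrm{MF}_n\to\mathrm{MF}_{n+1},$$
with $\mathrm{Sh}=\iota$ for $n=0$. By Lemma 3.2 and Proposition 4.1, $\mathrm{Sh}\,\mathcal C_{\beta'}\cong\mathcal C_{\mathrm{sh}(\beta')}$. By Proposition 4.1 and Theorem 6.1, $\varepsilon\,\mathrm{Sh}\cong\mathrm{Sh}\,\varepsilon$ on $\mathrm{MF}_n$ for $n\ge1$. All our functors commute with tensoring by objects pulled back from $\mathbb M$. Hence, in $\mathrm{MF}_m$,
$$\varepsilon^n\mathcal C_{\mathrm{sh}^m(\beta')}\cong\mathrm{Sh}^m\big(\mathbb H(\beta')\big)\cong\mathcal C_1\otimes\mathbb H(\beta').$$
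Since $\Phi_\beta$ commutes with $\varepsilon^n$, it follows that
$$\mathbb H\big(\beta\,\mathrm{sh}^m(\beta')\big)\cong\varepsilon^m\,\Phi_\beta\,\varepsilon^n\mathcal C_{\mathrm{sh}^m(\beta')}\cong\mathbb H(\beta)\otimes\mathbb H(\beta').$$
The writhe and the number of strands are additive, so the same holds for $\mathcal H$. ∎

## 7. Connections with other knot invariants

### 7.1. One strand

For $n=1$ we have $\mathrm{Quot}^{free}_1=\mathbb P(W)\times\mathbb C$ and $\mathbb S_{\tau^k}=\mathcal O(k)$. The terms of $\mathbb S_{\tau^k}\otimes\mathcal K$ are $\mathbf t^{-j}\Lambda^jW'\otimes\mathcal O(k-j)$ for $0\le j\le r$. At $\varphi=0$ the differential vanishes, and for $k>0$ we obtain
$$\mathbb H(\tau^k)|_0=\mathbb C[x_1]\otimes\bigoplus_j\mathbf t^{-j}\,\Lambda^jW'\otimes\mathrm{Sym}^{k-j}W,$$
$$\mathbb H(\tau^{-k})|_0=\mathbb C[x_1]\otimes\mathbf a^2\bigoplus_j\mathbf t^{\,j-1}\,\Lambda^jW'^\vee\otimes\mathrm{Sym}^{k-j}W^\vee. \tag{7.1}$$

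For $k=0$ only the terms $j=0$ and $j=r$ contribute, over all of $\mathbb M$. So the cone of multiplication by $x_1$ on $\mathbb H(1)$ is an extension of $\mathcal O_{\mathbb M}$ and $\mathbf t^{-1}\mathbf a^2\mathcal O_{\mathbb M}$. This gives the unknot relation of §1.3 in the localized group $K_0(\mathcal T)$.

### 7.2. Proof of Theorem 1.3

On $Z_i$ the section $\delta$ gives an exact sequence
$$0\to k_{\sigma_i}\to k_{\sigma_i^{-1}}\to\mathbf q^{-1}\mathcal O_{\delta=0}\to0 .$$
The locus $\delta=0$ is the divisor $x_i=x_{i+1}$ in the diagonal. Hence there is an exact triangle
$$\mathbb H(\sigma_i\beta)\to\mathbb H(\sigma_i^{-1}\beta)\to\mathbf q^{-1}\,\mathrm{Cone}\big(x_i-x_{i+1}:\mathbf q^2\,\mathbb H(\beta)\to\mathbb H(\beta)\big).$$
After normalization it gives, in $K_0(\mathcal T)$,
$$\mathbf a^{-1}[\mathcal H(\sigma_i\beta)]-\mathbf a\,[\mathcal H(\sigma_i^{-1}\beta)]=(\mathbf q^{-1}-\mathbf q)\,[\mathcal H(\beta)].$$
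Every skein triple has this form, because a link can be braided while a chosen crossing is kept fixed. With Theorems 1.1 and 1.2 and §7.1, we obtain a ring homomorphism $\mathrm{Sk}\to K_0(\mathcal T)[(1-\mathbf q^2)^{-1}]$. It is onto by the definition of $\mathcal T$.

The scheme $\mathrm{Quot}^{free}_n$ is projective over $\mathbb C^n$, and $\mathbb S_\beta$ is coherent. So the cohomology of $\mathcal H(\beta)|_0$ is finitely generated over $\mathbb C[x_1,\dots,x_n]$. Its $\mathbf q$-degrees are therefore bounded below, and each has finite dimension. These properties pass to all objects of $\mathcal T$. Thus $\chi_r$ is a ring homomorphism on $K_0(\mathcal T)$, with values in Laurent series in $\mathbf q$. The formulas for $\chi_r(A_{\pm k})$ follow from (7.1).

It remains to show that $\mathbf a,h_1,\dots,h_{r-1},h_1^*,\dots,h^*_{r-1}$ are algebraically independent. We may replace them by $\log\mathbf a^2$ and the power sums
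$$\sum_i\big(w_i^k-w_i'^{\,k}\big),\qquad 0<|k|<r .$$
Take the Jacobian matrix with respect to the variables $\log w_i,\log w_i'$. Up to rescaling of rows and columns it is $(z^k)$, where $|k|<r$ and $z$ runs through the $2r$ weights. This Vandermonde matrix has rank $2r-1$, which proves part (1).

Each element of $\mathrm{Sk}$ involves only finitely many $A_k$. So a nonzero element has nonzero image under $\chi_r$ for large $r$. This proves injectivity in part (2). ∎

### 7.3. Other matrices

The theories for different $r$ are compatible. Suppose $\varphi=\varphi_0\oplus1$, with $\varphi_0$ of size $r-1\ge1$. The last component of $\varphi(X,Y)v$ is then the last framing vector. This is a regular section, and its zero locus is the Quot scheme of rank $r-1$. So the restriction of $\mathcal H(L)$ to such matrices is the invariant of rank $r-1$.

For $r=1$ and $\varphi=x^my^k$, the differential of $\mathcal K$ is contraction with $X^mY^kv$. This is the differential proposed in [OR1] and studied in [OR4] for $\mathfrak{gl}(m|k)$ homology. Theorems 1.1 and 1.2 apply to every polynomial in $x,y$, and to every square matrix of such polynomials.

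The matrix $\varphi=x\cdot\mathrm{id}$ is fixed by a copy of $\mathrm{GL}_r\times\mathbb C^*\times\mathbb C^*$, on which $w_i'=\mathbf q^2w_i$ and $\mathbf a=\mathbf q^r$. The fibre of $\mathcal H(L)$ at this matrix is therefore a doubly graded invariant of annular links with an action of $\mathrm{GL}_r$. We expect it to agree with the annular homology of [QR], but we have not proved this.
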